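\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}

\newcommand{\op}[1]{\operatorname{#1}}
\newcommand{\ring}[1]{{\mathbb #1}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\floor}[1]{\lfloor #1\rfloor}
\newcommand{\nvol}{\widehat{\op{vol}}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\ppt}{ppt}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\Spec}{Spec}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\title[Rational singularities and splinters]{Rational singularities
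and splinters in large residual characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This article proves a transfer principle that carries rational
singularities from equal characteristic zero to complete local rings of
large residual characteristic, with no restriction on ramification or on
the degrees of defining equations. We deduce a mixed characteristic form
of the theorem of Hara and Mehta--Srinivas. In particular, a klt complete
intersection is a splinter once its residual characteristic is large in
terms of its dimension and a lower bound for its normalized volume. We
also show that in regular local rings of a given dimension, plus-pure
thresholds approach log canonical thresholds as the residual
characteristic grows, uniformly over all rings and all ideals.
\end{abstract}

\maketitle

Singularities in mixed characteristic can be measured by birational
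models or by finite covers. A ring that is mild by the second measure is
known to be mild by the first \cite{MS,BMP}. This article establishes a
converse in large residual characteristic, in every dimension. The proof
has three main inputs: Bhatt's theorems on absolute integral closures
\cite{Bh}, the description by Hara and Mehta--Srinivas of tight closure in
the reductions of a fixed variety \cite{Ha1,Ha2,MeS}, and the ultraproduct
method of Ax and Kochen \cite{AK}, in the form that Schoutens developed
for local rings \cite{Sch}.

Results in large characteristic often concern one variety over
$\ring{Q}$, reduced modulo almost all primes. Here the order of the
quantifiers is different. The bound on $p$ is chosen first, from a few
numerical invariants, and the conclusion holds for every complete local
ring with those invariants. The ring may be arbitrarily ramified, and we
do not assume that it has a resolution of singularities. Our interest is
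in mixed characteristic, although the proofs also apply to rings of
characteristic $p$.

The bounds on $p$ come from a compactness argument, and we have not
computed them. The theorems therefore do not decide whether any one given
ring is a splinter.

\section{Statement of results}

Throughout, $(R,\fm,k)$ is a Noetherian local ring of dimension $d\ge2$.
If $R$ is a domain, $R^+$ is its integral closure in an algebraic closure
of its fraction field. Rational powers of elements of $R$ exist in $R^+$
and are unique up to units. The ring $R$ is a \emph{splinter} if it is a
direct summand of each of its finite extensions.

Let $R$ be complete, of residual characteristic $p>0$. We call $R$
\emph{strongly $+$-rational} if it is normal and Cohen--Macaulay, and if
for all nonzero $g\in R$ and $\eta\in H^d_\fm(R)$ there is a rational
$\eps>0$ such that
\[
g^\eps\eta\ne0\quad\text{in } H^d_\fm(R^+).
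\]
In characteristic $p$, such a ring is $F$-rational. If $R$ is Gorenstein,
the condition says that for each $g\ne 0$ one of the maps $R\to R^+$,
$1\mapsto g^\eps$, is pure. In particular, $R$ is then a splinter, and
therefore klt.

Log discrepancies $A_\Delta(E)$, klt pairs $(R,\Delta)$ with
$\Delta\ge0$, and log canonical thresholds are defined using all prime
divisors $E$ on normal proper birational models of $\Spec R$. For an ideal
$\fa$, let
\[
\nu_\fa(u)=\lim_{n\to\infty}\tfrac1n\sup\{j\mid u^n\in\fa^j\}
\]
be the asymptotic Samuel function. When $R$ is a domain, it extends to
$R^+$. If $R$ is a complete Gorenstein splinter of positive residual
characteristic, the \emph{plus-pure threshold} of a nonzero proper ideal
is
\[
\ppt(\fa)=\sup\{\nu_\fa(z)\mid z\in R^+,\ \text{and }
R\xrightarrow{1\mapsto z}R^+\text{ is pure}\}.
\]
For principal ideals this is the invariant of \cite{CPQ}. The extension
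to all ideals follows the pattern of \cite{CFM}.

Fix a nonprincipal ultrafilter $\cU$ on $\ring{N}$, to which the words
\emph{almost all} will refer. A sequence of local rings $R_i$ of bounded
embedding dimension has a \emph{cataproduct}
\[
R_\infty=\varprojlim_N\ \prod\nolimits_{\cU}R_i/\fm_i^N .
\]
It is a complete Noetherian local ring. It contains $\ring{Q}$ if the
residual characteristics tend to infinity. Our first theorem is proved in
Section~\ref{sec:proof-transfer}.

\begin{theorem}[transfer of rational singularities]\label{thm:transfer}
Let $R_i$ be complete normal Cohen--Macaulay local rings of dimension $d$
and bounded multiplicity, with residual characteristics $p_i\to\infty$.
Assume that $R_\infty$ has rational singularities.
\begin{enumerate}
\item Almost all $R_i$ are strongly $+$-rational.
\item If the $R_i$ are Gorenstein, then for any nonzero proper ideals
$\fa_i\subset R_i$, the difference $\lct(\fa_i)-\ppt(\fa_i)$ tends to $0$
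along $\cU$.
\end{enumerate}
\end{theorem}

The remaining theorems are deduced from this one in
Section~\ref{sec:proof-uniform}. We need a numerical condition on the
$R_i$ that makes $R_\infty$ rational. For a system of parameters $x$ in a
pseudo-rational ring, the Brian\c{c}on--Skoda theorem of Lipman and
Teissier \cite{LT} says that $\nu_x(u)<d$ whenever $u\notin(x)$. For any
Cohen--Macaulay ring, we measure the room in this inequality by
\[
\beta(R)=\inf\ \max\{0,\,d-\nu_x(u)\}^d\ \ell(R/(x)),
\]
where $x$ runs over all systems of parameters and $u$ runs over
$R\setminus(x)$.

\begin{theorem}[a uniform criterion for $+$-rationality]\label{thm:beta}
For all $d$, $e$, and $\eps>0$, there exists $p_0$ such that every
complete Cohen--Macaulay local ring $R$ of dimension $d$, multiplicity at
most $e$, and residual characteristic $p>p_0$, with $\beta(R)\ge\eps$, is
strongly $+$-rational.
\end{theorem}

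For klt pairs, $\beta$ is bounded below by the normalized volume
\[
\nvol(R,\Delta)=\inf_{\fq}\ \lct(R,\Delta;\fq)^d\,e(\fq).
\]
Here $\fq$ runs over the $\fm$-primary ideals and $e(\fq)$ is the
multiplicity. Over $\ring{C}$, this is Li's normalized volume, by
\cite{Liu}.

\begin{theorem}[klt singularities]\label{thm:klt}
For all $d$, $e$, and $\eps>0$, there exists $p_0$ for which the following
holds. Let $R$ be a complete normal Cohen--Macaulay local ring of
dimension $d$, multiplicity at most $e$, and residual characteristic
$p>p_0$. If there is a klt pair $(R,\Delta)$ with
$\nvol(R,\Delta)\ge\eps$, then $R$ is strongly $+$-rational. If $R$ is
also Gorenstein, it is a splinter. For complete intersections, the
hypothesis on multiplicity can be omitted, and $p_0$ depends only on $d$
and $\eps$.
\end{theorem}

The closest earlier result in mixed characteristic is that of Ma,
Schwede, Tucker, Waldron, and Witaszek, who proved that klt surface
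singularities are BCM-regular for $p>5$ \cite[Theorem~7.11]{MST}. In
higher dimension, there are criteria that assume a Frobenius property of
a hypersurface section or of an exceptional divisor \cite{MS,MST}, and
there are computations for diagonal hypersurfaces \cite{Ya}. Cascini,
Tanaka, and Witaszek showed in characteristic $p$ that no bound depending
on the dimension alone is possible \cite{CTW}. The same is true in mixed
characteristic (Section~\ref{sec:example}), so the hypothesis on the
volume cannot simply be dropped.

For pairs on regular rings, we do obtain a bound that involves only the
dimension and the permitted error.

\begin{theorem}[uniform comparison of thresholds]\label{thm:threshold}
For all $d$ and $\eps>0$, there exists $p_0$ such that
\[
\lct(\fa)-\eps\ \le\ \ppt(\fa)\ \le\ \lct(\fa)
\]
for every nonzero proper ideal $\fa$ of every complete regular local ring
of dimension $d$ and residual characteristic $p>p_0$. With $p_0$ depending
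also on $e$, the same holds in every complete Gorenstein local ring $R$ of
dimension $d$ and multiplicity at most $e$, with $\beta(R)\ge\eps$.
\end{theorem}

The inequality on the right is known for all $p$ \cite{MS,BMP,CFM}. Lower
bounds close to the log canonical threshold have been obtained for
particular families of hypersurfaces \cite{CPQ,BJP,Ya}. Some error term
is necessary: the element $p^2+x^3$ of $\ring{Z}_p[[x]]$ has $\lct=5/6$
and $\ppt=5/6-1/(6p)$ when $p\equiv5\bmod 6$ \cite{CPQ}.

Let $\mathcal{T}_d\subset\ring{Q}$ be the set of log canonical thresholds
of proper ideals on smooth complex varieties of dimension $d$, including
the value $0$.

\begin{cor}\label{cor:limit}
Consider sequences of nonzero proper ideals $\fa_i$ in complete regular
local rings of dimension $d$ and mixed characteristic $(0,p_i)$, with
$p_i\to\infty$. The limits of the convergent sequences $\ppt(\fa_i)$ are
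exactly the elements of $\mathcal{T}_d$.
\end{cor}

For $F$-pure thresholds, this is a theorem of Bhatt, Hern\'andez, Miller,
and Musta\c{t}\u{a} \cite{BHMM}. From that article and from \cite{dFM} we
take the idea of truncating an ideal before passing to an ultraproduct.

\section{Review of duality, finite covers, and tight closure}

We use the basic theory of integral closure from \cite{HS}. In particular,
$\nu_\fa(u)\ge a/b$ if and only if $u^b\in\overline{\fa^a}$. In a domain,
$\nu_\fa(u)$ is the minimum of $w(u)/w(\fa)$ over the Rees valuations $w$
of $\fa$.

For a system of parameters $x=(x_1,\ldots,x_d)$, we write $x^{[n]}$ for
$(x_1^n,\ldots,x_d^n)$, and $[u/x]\in H^d_\fm(R)$ for the class of the
\v{C}ech cocycle $u/(x_1\cdots x_d)$. If $R$ is Cohen--Macaulay, then
$u\mapsto[u/x]$ identifies $R/(x)$ with the submodule annihilated by
$(x)$.

\subsection{Duality}\label{sec:duality}

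In this subsection, $R$ is an excellent normal local domain with a
dualizing complex. A \emph{model} is a normal scheme $Y$, projective and
birational over $\Spec R$. We write $Z$ for its closed fiber. A nonzero
$\theta\in\omega_R$ is a rational section of $\omega_Y$, and for a prime
divisor $E\subset Y$ we put
\[
A_\theta(E)=1+\ord_E(\theta).
\]
When $R$ contains $\ring{Q}$, it has log resolutions. We use Kempf's
criterion as the definition of rational singularities: $R$ is normal and
Cohen--Macaulay, and $A_\theta(E)>0$ for all $\theta$ and $E$.

Let $D$ be an effective integral divisor on $Y$. A class
$\eta\in H^d_\fm(R)=H^{d-1}(\Spec R\setminus\{\fm\},\cO)$ pulls back to
$H^{d-1}(Y\setminus Z,\cO(D))$. Composing with the boundary map gives
\[
H^d_\fm(R)\to H^d_Z(Y,\cO(D)).
\]
By Grothendieck duality, this is the Matlis dual of the inclusion of
$H^0(Y,\omega_Y(-D))$ in $\omega_R$. So the following are equivalent:
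\begin{equation}\label{eqn:dual}
\begin{split}
&\eta\text{ annihilates }H^0(Y,\omega_Y(-D));\\
&\text{the pullback of $\eta$ extends to a class in }H^{d-1}(Y,\cO(D)).
\end{split}
\end{equation}
The next lemma uses the \v{C}ech argument of \cite{LT}.

\begin{lem}\label{lem:cech}
Let $Y$ be the normalized blowup of a system of parameters $x$, with
$(x)\cO_Y=\cO(-G)$. Let $D$ be an effective $\ring{Q}$-divisor supported
on $G$. If $\eta$ annihilates $H^0(Y,\omega_Y(-\floor D))$, then
$\eta=[u/x^{[n]}]$ for some $n\ge1$ and some $u\in R$ with
$\op{div}_Y(u)\ge dnG-D$.
\end{lem}

\begin{proof}
The scheme $Y$ is covered by the $d$ affine charts on which the $x_j$
generate $\cO(-G)$. Every class in $H^{d-1}(Y,\cO(\floor D))$ is therefore
represented by a cocycle $u/(x_1\cdots x_d)^n$, where $u$ is a global
section of $\cO(\floor D-dnG)$. Such a section lies in
$H^0(Y\setminus Z,\cO)=R$. Now apply (\ref{eqn:dual}).
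\end{proof}

\begin{lem}\label{lem:extract}
Let $Y$ be a model, and let $\fc$ be an ideal such that $\fc\cO_Y$ is
invertible and ample. For large $N$, every prime divisor $E\subset Z$
defines a Rees valuation of $\fq=\fc+\fm^N$, and
$\ord_E(\fq)=\ord_E(\fc)$.
\end{lem}

\begin{proof}
Choose $N$ with $N\ord_E(\fm)>\ord_E(\fc)$ for these finitely many $E$.
Generators of $\fc$ define a finite map from $E$ to a projective space
over $k$. The residues of their ratios thus generate a field of
transcendence degree $d-1$ over $k$. It follows that the center of
$\ord_E$ on the blowup of $\fq$ has dimension $d-1$.
\end{proof}

If $k$ is infinite, then $\fq$ has a reduction generated by a system of
parameters, and this has the same Rees valuations.

\subsection{Finite covers}

We collect the facts that we use about $R^+$.

\begin{theorem}\label{thm:plus}
Let $R$ be a complete local domain of residual characteristic $p>0$, and
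let $B$ be the $p$-adic completion of $R^+$.
\begin{enumerate}
\item Every system of parameters of a finite extension of $R$ inside
$R^+$ is a regular sequence on $B$.
\item Let $Y\to\Spec R$ be proper, surjective, and generically finite,
with $Y$ integral, and let $Y^+$ be the absolute integral closure of $Y$.
If $\cL$ is an ample line bundle on $Y$, then $H^j_Z(Y^+,\cL^{-1})=0$ for
$j<d$, where $Z$ is the closed fiber.
\item If an ideal $I$ has $r$ generators, then
$\overline{I^{n+r-1}}\subset I^nB$ for all $n\ge1$.
\item If $R$ is normal and Gorenstein, and the map $R\to R^+$,
$1\mapsto f^t$, is pure, then $(R,t\op{div}f)$ is klt.
\end{enumerate}
\end{theorem}

Parts (1) and (2) are due to Bhatt \cite{Bh}, following Hochster and
Huneke in characteristic $p$ \cite{HH2}. For (2) in this generality, see
\cite[Theorem~C]{BMP}. Part (3) is in \cite{RVS}. Part (4) follows from
\cite[Theorem~6.21]{MS} and (1).

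\begin{lem}\label{lem:monomial}
Let $R$ be a complete Gorenstein splinter of positive residual
characteristic, and let $\fa$ be a nonzero proper ideal. Then
$\ppt(\fa)\le\lct(\fa)$. For every system of parameters $y$ and every
$N\ge1$,
\[
\ppt(\fa+(y^{[N]}))\le\ppt(\fa)+d/N.
\]
\end{lem}

\begin{proof}
Let $\eta$ generate the socle of $H^d_\fm(R)$. The map $1\mapsto z$ is
pure exactly when $z\eta\ne0$ in $H^d_\fm(R^+)=H^d_\fm(B)$. Let
$f_1,\ldots,f_r$ be nonzero generators of $\fa$. As in \cite{CFM}, we have
\begin{equation}\label{eqn:monomial}
\ppt(\fa)=\sup\{\alpha_1+\cdots+\alpha_r\mid
\alpha_j\in\ring{Q}_{\ge0},\ f_1^{\alpha_1}\cdots f_r^{\alpha_r}\eta\ne0\}.
\end{equation}
The inequality $\ge$ is clear. Conversely, suppose that $z\eta\ne0$ and
$\nu_\fa(z)\ge\lambda>0$. In a finite extension of $R$, the element $z$ is
integral over $I^{\floor{q\lambda}}$, where
$I=(f_1^{1/q},\ldots,f_r^{1/q})$. By Theorem~\ref{thm:plus}(3), some
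monomial of degree $\floor{q\lambda}-r+1$ in the $f_j^{1/q}$ does not kill
$\eta$. Letting $q\to\infty$ proves (\ref{eqn:monomial}).

The first assertion follows from (\ref{eqn:monomial}) and
Theorem~\ref{thm:plus}(4). For the second, apply (\ref{eqn:monomial}) to
the generators $f_1,\ldots,f_r,y_1^N,\ldots,y_d^N$. Since $y_j\eta=0$, the
exponent of each $y_j^N$ must be less than $1/N$.
\end{proof}

\subsection{Tight closure}\label{sec:tight}

Tight closure will be used only for graded rings over fields. We need
three results.

\begin{theorem}\label{thm:tight}\
\begin{enumerate}
\item Let $T$ be a normal local ring of dimension $d$, essentially of
finite type over a field of characteristic zero, with a resolution $W$.
Spread these data out over a sufficiently large finitely generated
$\ring{Z}$-algebra. In the fiber over every closed point, the tight closure
of zero in $H^d_\fm(T)$ is the kernel of $H^d_\fm(T)\to H^d_Z(W,\cO_W)$.
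\item Let $T$ be a complete local domain of characteristic $p$, let
$u\in T$, and let $I$ be an ideal. If there is a nonzero $h\in T^+$ with
$h^\eps u\in IT^+$ for all rational $\eps>0$, then $u\in I^*$.
\item If $I$ is a parameter ideal in an excellent local domain $T$ of
characteristic $p$, then $I^*=IT^+\cap T$.
\end{enumerate}
\end{theorem}

Part (1) is the theorem of Hara and Mehta--Srinivas \cite{Ha1,MeS}, in
the form given in \cite[\S5]{Ha2}. Part (2) is due to Hochster and Huneke
\cite{HH1}, and part (3) to Smith \cite{Sm}.

Write $k[X]=k[X_1,\ldots,X_d]$. If $k$ has positive characteristic, we
call $U\in k[X]^+$ \emph{persistent} if, for each nonzero $h\in k[X]^+$,
\[
h^\eps U\notin(X)\,k[X]^+\quad\text{for all small rational }\eps>0.
\]
This property is preserved by conjugation over $k[X]$.

Here is the corresponding notion over an algebraically closed field $K$
of characteristic zero. Let $S$ be a smooth projective variety of
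dimension $d-1$ with a line bundle $\cM$. Let
$X_1,\ldots,X_d\in H^0(S,\cM^b)$, with $b\ge1$, have no common zero and
define a generically finite morphism to $\ring{P}^{d-1}$. We call a section
$U\in H^0(S,\cM^{db-1})$ \emph{essential} if the \v{C}ech class of
$U/(X_1\cdots X_d)$ in $H^{d-1}(S,\cM^{-1})$ is nonzero.

\begin{lem}\label{lem:hara}
Suppose that a polynomial $\chi\in K[X][t]$ vanishes at an essential
section $U$. There is a finitely generated subring $A\subset K$,
containing the coefficients of $\chi$, with the following property. For
every homomorphism from $A$ to an algebraically closed field $k$ of
positive characteristic, the image of $\chi$ has a persistent root in
$k[X]^+$.
\end{lem}

\begin{proof}
The section ring $T=\bigoplus_{j\ge0}H^0(S,\cM^j)$ is a normal domain,
finite over $K[X]$. It is resolved by
$W=\Spec_S\bigoplus_{j\ge0}\cM^j$, and the fiber $Z$ over the vertex is
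the zero section. The image of $[U/X]$ in
\[
H^d_Z(W,\cO_W)=\bigoplus_{j<0}H^{d-1}(S,\cM^j)
\]
is the given nonzero class in degree $-1$.

Spread everything out over $A$ so that the geometric fibers of $T$ are
normal domains and this class is nonzero in every fiber. By
Theorem~\ref{thm:tight}(1), we may assume that $U\notin(X)^*$ in the fiber
$T_s$ over every closed point $s$ of $\Spec A$.

Let $A\to k$ be given. The element $U\in T_k\subset k[X]^+$ is a root of
the image of $\chi$. Suppose that it is not persistent. Apply
Theorem~\ref{thm:tight}(2) to the completion of $T_k$ at the vertex. Since
$(X)$ is primary to the vertex, we get $U\in(X)^*$ in $T_k$. By
Theorem~\ref{thm:tight}(3), $U\in(X)T'$ for a finite extension $T'$ of
$T_k$. Spread this relation out over a finitely generated $A$-subalgebra
of $k$, and specialize at a general closed point. We obtain the same
relation in a finite extension of some $T_s$. Hence $U\in(X)^*$ in $T_s$,
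which is a contradiction.
\end{proof}

\section{The Brian\c{c}on--Skoda invariant}

This section relates $\beta(R)$ to the singularities of birational
geometry.

\subsection{Klt pairs}

\begin{lem}\label{lem:klt}
Let $R$ be complete, normal, and Cohen--Macaulay, and let $(R,\Delta)$ be
klt. Let $x$ be a system of parameters and $u\notin(x)$. Then $(x)$ has a
Rees valuation $\ord_E$ such that
\[
A_\Delta(E)\le d\ord_E(x)-\ord_E(u).
\]
Consequently, $\overline{(x)^d}\subset(x)$ and
$\beta(R)\ge\nvol(R,\Delta)$.
\end{lem}

\begin{proof}
On the normalized blowup $Y$ of $(x)$, let $D$ be the exceptional divisor
whose coefficient along $E$ is $\max\{0,d\ord_E(x)-\ord_E(u)\}$. The
nonzero class $[u/x]$ extends to $H^{d-1}(Y,\cO(D))$. By
(\ref{eqn:dual}), $H^0(Y,\omega_Y(-D))\ne\omega_R$. So there are
$\theta\in\omega_R$ and an exceptional $E$ with
$A_\theta(E)\le\ord_E(D)$. Since $\op{div}_R(\theta)+\Delta$ is effective,
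we have $0<A_\Delta(E)\le A_\theta(E)$. This proves the displayed
inequality.

Dividing by $\ord_E(x)$ gives $\nu_x(u)<d$ and
$\lct(R,\Delta;(x))\le d-\nu_x(u)$. Finally, $e((x))=\ell(R/(x))$.
\end{proof}

\subsection{Rational singularities}

\begin{lem}\label{lem:positive}
Let $R$ be complete and Cohen--Macaulay, with $\beta(R)>0$. Then $R$ is a
normal domain. If $R$ contains $\ring{Q}$, it has rational singularities.
\end{lem}

\begin{proof}
A nonzero nilpotent $u$ lies outside some parameter ideal $(x)$, and
$\nu_x(u)=\infty$. So $R$ is reduced.

We claim that $\overline{(z)^h}\subset(z)$ whenever $z=(z_1,\ldots,z_h)$,
with $h\ge1$, is part of a system of parameters. Suppose that
$u\in\overline{(z)^h}\setminus(z)$. Extend $z$ to a system of parameters
$(z,y)$ with $u\notin(z,y)$. Put
\[
x=(z,y_1^N,\ldots,y_{d-h}^N),\qquad u_N=u\,(y_1\cdots y_{d-h})^{N-1}.
\]
Then $u_N\notin(x)$, because $(z,y)$ is a regular sequence. Also,
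\[
\nu_x(u_N)\ge d-(d-h)/N,\qquad \ell(R/(x))=N^{d-h}\,\ell(R/(z,y)).
\]
Thus $\beta(R)=O(N^{-h})$ as $N\to\infty$. This contradiction proves the
claim. The case $h=1$ shows that $R$ is normal.

Now assume that $R$ contains $\ring{Q}$. Suppose that some
$\theta\in\omega_R$ has a pole along a prime divisor $E$ of a resolution.
Let $P$ be the center of $E$, of height $h\ge2$. By
Lemma~\ref{lem:extract}, $E$ appears on the normalized blowup $Y$ of a
system of parameters $z$ of $R_P$. Then $H^0(Y,\omega_Y)\ne\omega_{R_P}$,
so a nonzero class annihilates $H^0(Y,\omega_Y)$. Apply
Lemma~\ref{lem:cech} with $D=0$. After replacing the $z_j$ by powers, we
obtain $u\in\overline{(z)^h}\setminus(z)$ in $R_P$.

By prime avoidance, the ideal $(z)R_P$ has generators that are part of a
system of parameters of $R$. Multiplying $u$ by a suitable element outside
$P$ now contradicts the claim.
\end{proof}

\subsection{An example}\label{sec:example}

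Let $p\equiv2\bmod3$ be odd, let $\pi^p=p$, and put
\[
R=\ring{Z}_p[\pi][[x,y,z]]/(x^3+y^3+z^3+\pi^{3p}).
\]
Blowing up the singular point is crepant and lowers the exponent of $\pi$
by $3$. After $p$ steps we reach a regular scheme, so $R$ is klt. On the
other hand,
\[
z^{2p}=z\,(z^3)^{(2p-1)/3}=ax^p+by^p+cp
\]
for some $a,b,c\in R$. Hence $(z^2-a^{1/p}x-b^{1/p}y)^p\in pR^+$, and so
$z^2\in(x,y,\pi)R^+$. Since $z^2\notin(x,y,\pi)R$, the ring $R$ is not a
splinter. These rings all have dimension $3$ and multiplicity $3$.

\section{Initial forms}

In this section we attach a polynomial over the residue field to a
\v{C}ech cocycle. In residual characteristic $p$, a persistent root of
this polynomial forces the class of the cocycle to survive in all finite
covers. In characteristic zero, every nonzero class on a rational
singularity has a cocycle whose polynomial has an essential root.

\subsection{The initial polynomial}\label{sec:initial}

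Let $R$ be a complete normal local domain with a system of parameters $x$.
Let $w$ be a Rees valuation of $(x)$, extended to $R^+$. Its center on the
blowup of $(x)$ is the generic point of $\ring{P}^{d-1}_k$. We may
therefore normalize $w$ so that $w(x_j)=1$ for all $j$, and the classes
$X_j$ of the $x_j$ in the domain $\op{gr}_wR^+$ are algebraically
independent over $k$.

If $z\in R^+$ and $\nu_x(z)\ge s$, with $s\ge0$ rational, write
$\ini_w^s(z)$ for the class of $z$ in degree $s$. It may be zero. An
equation of integral dependence for a power $z^b$ over $(x)^{bs}$ shows
that $\ini^s_w(z)$ is integral over $k[X]$. We embed the domain generated
by these classes in $k[X]^+$.

Now let $u\in R$ and $0<s\le\nu_x(u)$. Choose generators $m_1,\ldots,m_n$
of $\fm$ and a positive rational $\delta\le\min\nu_x(m_l)$. Give the
$x_j$ weight $1$, give $u$ weight $s$, and give the $m_l$ weight $\delta$.
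Let $I_r$ be the ideal generated by the monomials of weight at least $r$
in these elements. The graded ring
\[
\cG=\bigoplus_{r\ge0}I_r/I_{>r}
\]
is a quotient of $k[X,t,t_1,\ldots,t_n]$, where $t$ corresponds to $u$.
Equations of integral dependence again show that $\cG$ is finite over
$k[X]$. Its rank over $k[X]$ is $e((x))$, as one sees by comparing the
growth of colengths in
\[
(x)^r\subset I_r\subset\overline{(x)^r},\qquad r\in\ring{N}.
\]
The \emph{initial polynomial} $\chi$ of $(x,u,s)$, relative to these
choices, is the characteristic polynomial of $t$ on
$\cG\otimes_{k[X]}k(X)$. By integrality, $\chi\in k[X][t]$.

\begin{lem}\label{lem:roots}
The roots of $\chi$ in $k[X]^+$ are the conjugates over $k[X]$ of the
elements $\ini_w^s(u)$, as $w$ runs over the Rees valuations of $(x)$.
\end{lem}

\begin{proof}
For each $w$ there is a homomorphism from $\cG$ to $\op{gr}_wR$, which is
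a domain containing $k[X]$. It is enough to show that the common kernel is
nilpotent. If the class of $f\in I_r$ is in every kernel, then
$\nu_x(f)>r$. Hence $f^N\in(x)^{\floor{Nr}+1}\subset I_{>Nr}$ for large
$N$.
\end{proof}

\subsection{Positive residual characteristic}

The next proof is a \v{C}ech form of the argument used in \cite[\S7]{BMP}
to lift sections from a divisor. Compare also \cite[Lemma~7.2]{MST}.

\begin{theorem}\label{thm:lift}
Let $R$ be a complete normal local domain of residual characteristic
$p>0$. Let $x$ be a system of parameters, let $0<c<d$ be rational, and let
$u\in R$ satisfy $\nu_x(u)\ge d-c$. Assume that the initial polynomial of
$(x,u,d-c)$ has a persistent root. Then $\eta=[u/x]$ has the following
properties in $H^d_\fm(R^+)$.
\begin{enumerate}
\item For each nonzero $g\in R$, we have $g^\eps\eta\ne0$ for small
$\eps>0$.
\item For each $c'<c$, there are rational $\gamma_j\ge0$ with
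$\sum\gamma_j\ge c'$ and $x_1^{\gamma_1}\cdots x_d^{\gamma_d}\eta\ne0$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:roots}, there is a Rees valuation $w$ for which
$U=\ini_w^{d-c}(u)$ is persistent. Let $Y$ be the normalized blowup of
$(x)$, with $(x)\cO_Y=\cO(-G)$.

We first prove the following claim. \emph{Let $z\in R^+$ satisfy
$\nu_x(z)\ge s$, where $0<s<d$ is rational. If $[z/x]=0$ in
$H^d_\fm(R^+)$, then $\ini_w^s(z)\in(X)\,k[X]^+$.}

On a finite cover of $Y$, the divisor $-(d-s)G$ is Cartier and ample. By
Theorem~\ref{thm:plus}(2), the restriction map
\[
H^{d-1}(Y^+,\cO((d-s)G))\to H^{d-1}(Y^+\setminus Z,\cO)=H^d_\fm(R^+)
\]
is injective. So the cocycle $z/(x_1\cdots x_d)$ is a coboundary with
values in $\cO((d-s)G)$. Clearing denominators gives, for some $n\ge2$,
\[
z\,(x_1\cdots x_d)^{n-1}=\sum_j b_jx_j^n,\qquad b_j\in R^+,\quad
\nu_x(b_j)\ge(d-1)n-(d-s).
\]
Take classes in degree $dn-(d-s)$. The classes of the $b_j$ are integral
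over $k[X]$, so
\[
\ini_w^s(z)\,(X_1\cdots X_d)^{n-1}\in(X_1^n,\ldots,X_d^n)\,k[X]^+.
\]
After localization at the origin of $k[X]$, the $X_j$ form a regular
sequence on $k[X]^+$ \cite{HH2}. The claim follows.

We prove (1). Let $\Gamma\subset Y$ be the strict transform of
$\op{div}(g)$. For large $n$, the sheaf $\cO(-\Gamma-nG)$ has a global
section that generates it at the center of $w$. By normality, this
section is a multiple of $g$ in $R$. Replacing $g$ by this multiple, we
may assume that $\nu_x(g)=w(g)=n$. Then $h=\ini_w^n(g)$ is nonzero. For
small $\eps$, the number $s=d-c+\eps n$ is less than $d$, and
\[
\ini_w^s(g^\eps u)=h^\eps U\notin(X)\,k[X]^+.
\]
The claim gives $g^\eps\eta\ne0$.

We prove (2). Choose positive integers $a,q$ with $c'\le a/q\le c-d/q$,
and put $J=(x_1^{1/q},\ldots,x_d^{1/q})$. Suppose that $J^a\eta=0$. The
generators of $J$ form a regular sequence on the completion $B$ of $R^+$,
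so
\[
u\in\big((x)B:J^a\big)=(x)B+J^{d(q-1)-a+1}B.
\]
Since $(x)$ contains a power of $p$, the same membership holds in $R^+$.
Thus $u-u'\in(x)R^+$ for some $u'$ with
$\nu_x(u')\ge d-(a+d-1)/q>d-c$. Then $\ini_w^{d-c}(u-u')=U$, and the claim
gives $U\in(X)\,k[X]^+$. This contradicts persistence.
\end{proof}

\subsection{Characteristic zero}

We use the tie-breaking method of birational geometry to find a single
divisor that detects a given class.

\begin{theorem}\label{thm:zero}
Let $R$ be a complete local ring containing $\ring{Q}$, with rational
singularities. Let $\fb$ be an $\fm$-primary ideal and $\lambda\ge0$ a
rational number such that
\begin{equation}\label{eqn:pair}
A_\theta(E)>\lambda\ord_E(\fb)\quad\text{for all nonzero
$\theta\in\omega_R$ and all $E$}.
\end{equation}
For each nonzero $\eta\in H^d_\fm(R)$, there are a system of parameters
$x$, an element $u\in R$, and an integer $b\ge1$ such that
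\begin{enumerate}
\item $\eta=[u/x]$, $\ \nu_x(u)\ge d-1/b$, and $\nu_\fb(x_j)\ge b\lambda$
for all $j$;
\item the initial polynomial of $(x,u,d-1/b)$ vanishes at an essential
section over the algebraic closure $\bar k$.
\end{enumerate}
\end{theorem}

Condition (\ref{eqn:pair}) always holds for $\lambda=0$. If $R$ is
Gorenstein, it holds for $\lambda<\lct(\fb)$.

\begin{proof}
\emph{Choice of a divisor.} Take a projective log resolution $Y$, with
$\fm\cO_Y=\cO(-M)$ and $\fb\cO_Y=\cO(-C)$. We may assume that one simple
normal crossing divisor contains the exceptional locus and supports an
effective divisor whose negative is ample. Choose an effective
$\ring{Q}$-divisor $H$ with this support such that $-H$ is ample, and put
\[
D_s=\lambda C+H+sM,\qquad s\ge0.
\]
Each $-D_s$ is ample. We take $H$ so small that
$\floor{D_0}=\floor{\lambda C}$. We also require that no $D_s$ have
integer coefficients along two different components of $M$. This excludes
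only a locally finite union of hyperplanes in the space of coefficients
of $H$.

Let $W_s=H^0(Y,\omega_Y(-\floor{D_s}))$. Every element of $\omega_R$ is
regular on $Y$, and $\floor{D_s}$ is supported on $M$. So $W_s$ is the
submodule of $\omega_R$ defined by vanishing conditions along the
components of $M$ alone.

By (\ref{eqn:pair}), $W_0=\omega_R$. Since $\bigcap W_s=0$, Chevalley's
lemma shows that $W_s$ eventually lies in any given $\fm^N\omega_R$. Hence
there is a least $s$ such that $\eta$ annihilates $W_s$. It is positive
and rational. Put $D=D_s$. By the choice of $H$, exactly one component $S$
of $M$ has an integer coefficient in $D$. By the minimality of $s$, there
is a form
\[
\theta\in H^0(Y,\omega_Y(S-\floor D))\subset\omega_R
\]
that is not annihilated by $\eta$.

The pair $(Y,S+\{D\})$ has simple normal crossings, and $S$ is its only
component with coefficient $1$. Every prime divisor $E\ne S$ over $Y$
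therefore has positive log discrepancy for this pair. Since
$\op{div}_Y(\theta)+S+\{D\}\ge D$, it follows that
\begin{equation}\label{eqn:plt}
A_\theta(E)>\ord_E(D)\ \text{ for }E\ne S,\qquad A_\theta(S)\ge\ord_S(D).
\end{equation}

\emph{Choice of a cocycle.} Take $b_0\ge1$ such that $b_0D$ is integral
and $\cO(-b_0D)$ is generated by its ideal $\fc$ of global sections. Let
$N$ be so large that Lemma~\ref{lem:extract} applies and
$NM\ge b_0\lambda C$. Let $x$ generate a minimal reduction of
$\fc+\fm^N$. On the normalized blowup $\bar Y$ of $(x)$, write
$(x)\cO_{\bar Y}=\cO(-G)$.

Every component of $M$ appears on $\bar Y$, and has the same coefficient
in $G/b_0$ as in $D$. Thus
\[
H^0(\bar Y,\omega_{\bar Y}(-\floor{G/b_0}))\subset W_s.
\]
Lemma~\ref{lem:cech} gives $\eta=[u/x^{[n]}]$ with
$\op{div}(u)\ge(dn-1/b_0)G$. Replace $x$ by $x^{[n]}$ and $G$ by $nG$, and
put $b=nb_0$. Then $\nu_x(u)\ge d-1/b$. For every prime divisor $E$ over
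$R$, we have
\begin{equation}\label{eqn:sandwich}
\lambda\ord_E(\fb)\le\ord_E(x)/b\le\ord_E(D),
\end{equation}
with equality on the right for $E=S$. This proves (1).

\emph{Restriction to the divisor.} Let $Y'$ be a resolution that
dominates $Y$ and $\bar Y$, and on which the pullback of $G$ has simple
normal crossing support. We denote this pullback again by $G$. Let $S'$ be
the strict transform of $S$. Its coefficient in $G/b$ is a positive
integer. By (\ref{eqn:plt}) and (\ref{eqn:sandwich}),
\[
\theta\in H^0(Y',\omega_{Y'}(S'-\floor{G/b})).
\]
So, by (\ref{eqn:dual}), $\eta$ does not extend to
$H^{d-1}(Y',\cO(\floor{G/b}-S'))$. But the cocycle $u/(x_1\cdots x_d)$
extends it to a class in $H^{d-1}(Y',\cO(\floor{G/b}))$. The restriction of
this class to $S'$ is therefore a nonzero element
\[
\zeta\in H^{d-1}(S',\cL),\qquad\text{where }\cL=\cO(\floor{G/b})|_{S'}.
\]

Replace $S'$ by a component of $S'_{\bar k}$ on which $\zeta$ is nonzero.
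The restriction $\Theta$ of $\{G/b\}$ to $S'$ has simple normal crossing
support and coefficients in $[0,1)$. Kawamata's covering lemma
\cite[Proposition~4.1.12]{Laz} gives a finite cover $\phi:S''\to S'$, with
$S''$ smooth and $\phi^*\Theta$ integral. Define $\cM$ by
\[
\cM^{-1}=\phi^*\cL\otimes\cO(\phi^*\Theta).
\]
Since $\floor\Theta=0$ and the characteristic is zero, the normalized
trace splits $\cL\to\phi_*\cM^{-1}$. Hence $\zeta$ remains nonzero in
$H^{d-1}(S'',\cM^{-1})$.

The bundle $\cM^b$ is the pullback of $\cO(-G)$. The $x_j$ give sections
$X_j$ of it without common zero. They define a generically finite map to
$\ring{P}^{d-1}$, because $S$ defines a Rees valuation $v$ of $(x)$. The
element $u$ gives a section $U$ of $\cM^{db-1}$, and the image of $\zeta$
is the class of $U/(X_1\cdots X_d)$. Thus $U$ is essential.

Finally, $X_j/X_1$ and $U^b/X_1^{db-1}$ are the pullbacks of the residues
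along $S$ of $x_j/x_1$ and $u^b/x_1^{db-1}$. After multiplication by a
$b$th root of unity, $U$ is therefore conjugate to $\ini_v^{d-1/b}(u)$
over $k[X]$. Lemma~\ref{lem:roots} gives (2).
\end{proof}

\section{Transfer principles}\label{sec:tp}

In this section, the $R_i$ are complete Cohen--Macaulay local rings of
dimension $d$ and multiplicity at most $e$, with residue fields $k_i$ of
characteristic $p_i\to\infty$.

\subsection{Transfer of conditions of finite order}\label{sec:finite}

When $p_i>e$, the ideal $\fm_i$ has a reduction generated by a system of
parameters $y_i$. Indeed, $\op{gr}_{\fm_i}R_i$ is equidimensional of
degree at most $e$. In choosing a linear system of parameters for it, we
must avoid at most $e$ proper subspaces at each step, and $k_i$ has more
than $e$ elements. It follows that
\begin{equation}\label{eqn:hilbert}
\ell(R_i/(y_i)^N)=e(R_i)\binom{N+d-1}{d}.
\end{equation}
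In particular, $\fm_i^e\subset(y_i)$, and the embedding dimensions are
bounded.

We recall the basic properties of the cataproduct $(R_\infty,\fm)$ from
\cite{Sch}. Each element $u$ is represented by a sequence $(u_i)$, and
$R_\infty/\fm^N=\prod_\cU R_i/\fm_i^N$. The residue field is
$F=\prod_\cU k_i$. For an $\fm$-primary ideal $\fq$, we choose sequences
representing finitely many generators, and we let $\fq_i$ be the ideal
that they generate in $R_i$. If $\fm^N\subset\fq$, then
$\fm_i^N\subset\fq_i$ for almost all $i$, by Nakayama's lemma. Hence
\begin{equation}\label{eqn:quotient}
R_\infty/\fq=\prod\nolimits_\cU R_i/\fq_i.
\end{equation}

\begin{lem}\label{lem:finite}
The ring $R_\infty$ is Cohen--Macaulay of dimension $d$. It is Gorenstein,
or regular, if the $R_i$ are. Each of the following statements, if true
in $R_\infty$, is true of the representatives in almost all $R_i$. Here
$\fq$ is $\fm$-primary, and $x,x'$ are systems of parameters.
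\begin{enumerate}
\item $\ell(R_\infty/\fq)=n$; or $u\in\fq$; or $u\notin\fq$.
\item $\nu_\fq(u)\ge s$, where $s$ is rational.
\item $[u/x]=[u'/x']$.
\end{enumerate}
In particular, if $\beta(R_i)\ge\eps$ for all $i$, then
$\beta(R_\infty)\ge\eps$.
\end{lem}

\begin{proof}
Statement (1) follows from (\ref{eqn:quotient}). Let $y$ be represented
by $(y_i)$. By (\ref{eqn:hilbert}), $R_\infty$ has dimension $d$ and
$e((y))=\ell(R_\infty/(y))$. So it is Cohen--Macaulay. The ring
$R_\infty/(y)$ has the same length and socle dimension as almost all
$R_i/(y_i)$. This gives the assertions about regular and Gorenstein rings.

An element $f$ is integral over an $\fm$-primary ideal $I$ exactly when,
for some $n$, the power $f^n$ lies in the $\fm$-primary ideal
$\sum_{j=1}^nI^jf^{n-j}$. Thus (2) follows from (1).

For (3), write $x'^{[n]}=\Phi x$ for some $n$ and some matrix $\Phi$. The
equality of classes says that
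\[
u\det\Phi-u'\,(x'_1\cdots x'_d)^{n-1}\in(x'^{[n]}).
\]
For almost all $i$, the equation $x_i'^{[n]}=\Phi_ix_i$ holds modulo any
prescribed power of $\fm_i$. We can make it exact by changing the entries
of $\Phi_i$ by elements of $(x_i'^{[n]})$. So (3) also follows from (1).

The last assertion follows from (1), (2), and the definition of $\beta$.
\end{proof}

\subsection{Transfer of initial polynomials}

Embed an algebraic closure $\bar F$ of $F$ in $\prod_\cU\bar k_i$. A
finitely generated subring $A\subset\bar F$ is finitely presented over
$\ring{Z}$. Its inclusion is therefore induced by homomorphisms
$A\to\bar k_i$, defined for almost all $i$. We call the image of a
polynomial under one of these its \emph{reduction}.

\begin{lem}\label{lem:poly}
Assume that $R_\infty$ and the $R_i$ are normal. Let $\chi$ be the initial
polynomial of a triple $(x,u,s)$ in $R_\infty$. For almost all $i$, the
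reduction of $\chi$ is the initial polynomial of $(x_i,u_i,s)$.
\end{lem}

\begin{proof}
In the construction of Section~\ref{sec:initial} for $R_i$, we use
representatives of the generators $m_l$, with the same weights. This is
permitted by Lemma~\ref{lem:finite}(2). Let $\cG$ and $\cG_i$ be the
resulting graded rings. Both have rank $\rho=\ell(R_\infty/(x))$ over the
polynomial ring in $X$, because $R_\infty$ and $R_i$ are Cohen--Macaulay.

Choose finitely many homogeneous relations presenting $\cG$ as a quotient
of $F[X,t,t_1,\ldots,t_n]$. They define an algebra $\cG_A$ over a finitely
generated subring $A\subset F$. After enlarging $A$, we may assume that
$\cG_A[1/h]$ is free of rank $\rho$ over $A[X][1/h]$, for some nonzero
$h\in A[X]$.

Each relation asserts that an element of $R_\infty$ belongs to one of the
$\fm$-primary ideals $I_{>r}$. By Lemma~\ref{lem:finite}(1), there is a
surjection $\cG_A\otimes_Ak_i\to\cG_i$ for almost all $i$. The reduction
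of $h$ is nonzero for almost all $i$, and then both sides have rank $\rho$
over $k_i[X]$. The surjection is thus an isomorphism over $k_i(X)$, and the
characteristic polynomials of $t$ agree.
\end{proof}

\section{Splinters and thresholds}

\subsection{Strategy}

One might try to prove Theorem~\ref{thm:transfer} by carrying a resolution
of $R_\infty$ over to $R_i$. This fails, because the rings agree only to
finite order, and a non-isolated singularity is not determined by any
finite jet. A second obstacle is that the conclusion concerns covers of
$R_i$ of all degrees, including degrees divisible by $p_i$. Such covers
have no finite counterpart over $R_\infty$.

Instead, we carry over one polynomial for each cohomology class. The
resolution is used only in $R_\infty$, to choose the cocycle. The finite
covers are treated only in $R_i$, by Theorem~\ref{thm:lift}.

\subsection{Transfer of rational singularities}\label{sec:proof-transfer}

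We assume the hypotheses of Theorem~\ref{thm:transfer}, and we keep the
systems of parameters $y_i$ from Section~\ref{sec:finite}.

\begin{lem}\label{lem:main}
For each $i$, let $\eta_i$ be a nonzero element of the socle of
$H^d_{\fm_i}(R_i)$. Let $\fb\subset R_\infty$ and $\lambda$ satisfy
(\ref{eqn:pair}). For almost all $i$, the following hold in
$H^d_{\fm_i}(R_i^+)$.
\begin{enumerate}
\item For each nonzero $g\in R_i$, we have $g^\eps\eta_i\ne0$ for small
$\eps>0$.
\item For each $\lambda'<\lambda$, there is $z\in R_i^+$ with
$\nu_{\fb_i}(z)\ge\lambda'$ and $z\eta_i\ne0$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $\eta_i=[a_i/y_i]$ with $a_i\notin(y_i)$. By (\ref{eqn:quotient}),
the corresponding class $\eta=[a/y]$ of $R_\infty$ is nonzero. Choose $x$,
$u$, and $b$ for $\eta$ by Theorem~\ref{thm:zero}. By
Lemma~\ref{lem:finite}, for almost all $i$ we have
\[
\eta_i=[u_i/x_i],\qquad\nu_{x_i}(u_i)\ge d-1/b,\qquad
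\nu_{\fb_i}(x_{i,j})\ge b\lambda.
\]
The initial polynomial of $(x,u,d-1/b)$ vanishes at an essential section.
By Lemmas~\ref{lem:hara} and~\ref{lem:poly}, the initial polynomial of
$(x_i,u_i,d-1/b)$ has a persistent root for almost all $i$.

Apply Theorem~\ref{thm:lift} with $c=1/b$. Its first part gives (1). Its
second part gives monomials $z$ in the $x_{i,j}$, of degree arbitrarily
close to $1/b$ or larger, with $z\eta_i\ne0$. This gives (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:transfer}]
Suppose that (1) fails. For almost all $i$, there is a nonzero
$g_i\in R_i$ such that the classes killed in $H^d_{\fm_i}(R_i^+)$ by every
$g_i^\eps$ form a nonzero submodule of $H^d_{\fm_i}(R_i)$. This submodule
meets the socle, contrary to Lemma~\ref{lem:main}(1) with $\lambda=0$.

We turn to (2). By (1), almost all $R_i$ are splinters, and so they are
klt. Fix $N$, and put $\fb_i=\fa_i+(y_i^{[N]})$. These ideals have bounded
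colength and boundedly many generators. They therefore represent an
$\fm$-primary ideal $\fb$ of the Gorenstein ring $R_\infty$. Let
$\lambda_N=\lct(\fb)$. This is a positive rational number, computed by a
divisor $E_0$ in the closed fiber of a log resolution.

We claim that $\lct(\fb_i)\le\lambda_N$ for almost all $i$. By
Lemma~\ref{lem:extract}, $E_0$ appears on the normalized blowup $Y$ of a
system of parameters $x$ of $R_\infty$. On $Y$, put
$D=\sum_E\lambda_N\ord_E(\fb)E$. A generator of $\omega_{R_\infty}$ has
order $\ord_{E_0}(D)-1$ along $E_0$, so it is not a section of
$\omega_Y(-\floor D)$. Hence a nonzero class annihilates
$H^0(Y,\omega_Y(-\floor D))$. By Lemma~\ref{lem:cech}, after replacing the
$x_j$ by powers, there is $u\notin(x)$ such that
\[
u^n\,\fb^{n\lambda_N}\subset\overline{(x)^{nd}},
\]
where $n\ge1$ is chosen to make $n\lambda_N$ an integer.

By Lemma~\ref{lem:finite}, both this inclusion and the condition
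$u\notin(x)$ hold for the representatives in almost all $R_i$.
Lemma~\ref{lem:klt} then gives a divisor $E$ over $R_i$ whose log
discrepancy is at most
\[
d\ord_E(x_i)-\ord_E(u_i)\le\lambda_N\ord_E(\fb_i).
\]
This proves the claim.

On the other hand, for each rational $\lambda<\lambda_N$,
Lemma~\ref{lem:main}(2) gives $\ppt(\fb_i)\ge\lambda$ for almost all $i$.
Combining these facts with Lemma~\ref{lem:monomial}, we obtain
\begin{equation}\label{eqn:final}
\lambda_N-\frac{d+1}{N}\le\ppt(\fa_i)\le\lct(\fa_i)\le\lct(\fb_i)\le\lambda_N
\end{equation}
for almost all $i$. Since $N$ is arbitrary, (2) follows.
\end{proof}

\subsection{Uniform bounds}\label{sec:proof-uniform}

\begin{proof}[Proof of Theorem~\ref{thm:beta}]
Otherwise, there is a sequence of counterexamples $R_i$ with
$p_i\to\infty$. By Lemma~\ref{lem:finite}, $\beta(R_\infty)\ge\eps$. By
Lemma~\ref{lem:positive}, the $R_i$ are normal and $R_\infty$ has rational
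singularities. This contradicts Theorem~\ref{thm:transfer}(1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:klt}]
By Lemma~\ref{lem:klt}, $\beta(R)\ge\eps$, so Theorem~\ref{thm:beta}
applies. It remains to bound the multiplicity of a klt complete
intersection in terms of $d$. We argue as in \cite{HW}.

After a finite \'etale extension, which preserves the multiplicity and the
klt condition, $\fm$ has a reduction generated by a system of parameters
$x$. By Lemma~\ref{lem:klt}, $\fm^d\subset\overline{(x)^d}\subset(x)$. The
ring $R/(x)$ is an Artinian complete intersection, say of embedding
dimension $r$. Its socle is generated by the determinant of an $r\times r$
matrix with entries in $\fm$. Thus $r\le d-1$, and
\[
e(R)=\ell(R/(x))\le\binom{r+d-1}{d-1}\le\binom{2d-2}{d-1}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:threshold}]
Suppose that $(R_i,\fa_i)$ are counterexamples with $p_i\to\infty$. If the
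$R_i$ are regular, then so is $R_\infty$. In the Gorenstein case, the $R_i$
are normal and $R_\infty$ has rational singularities, as in the proof of
Theorem~\ref{thm:beta}. In both cases, Theorem~\ref{thm:transfer} and
Lemma~\ref{lem:monomial} give a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:limit}]
We use three facts from \cite{dFM}. The set $\mathcal{T}_d$ is closed. It
contains the thresholds of ideals on smooth $d$-dimensional varieties over
any field of characteristic zero. The thresholds of ideals primary to the
origin of $\ring{C}^d$ are dense in it.

Suppose that $\ppt(\fa_i)$ converges. The ring $R_\infty$ is a power series
ring over $F$, and its $\fm$-primary ideals are generated by polynomials.
So the numbers $\lambda_N$ in (\ref{eqn:final}) belong to $\mathcal{T}_d$.
They converge to $\lim\ppt(\fa_i)$, which therefore lies in
$\mathcal{T}_d$.

Conversely, take $R_i=W(\overline{\ring{F}}_{p_i})[[x_2,\ldots,x_d]]$. Then
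$F\cong\ring{C}$. For an $\fm$-primary ideal $\fa\subset R_\infty$,
(\ref{eqn:final}) shows that $\ppt(\fa_i)$ tends to $\lct(\fa)$ along a
subsequence. Density and a diagonal argument complete the proof.
\end{proof}

\section{Open problems}

\subsection{The rate of convergence}

Our proof gives no estimate for $p_0$ in Theorem~\ref{thm:threshold}. The
example $p^2+x^3$ shows that the error can be of order $1/p$. \emph{Is
there a constant $C_d$ such that $\lct(\fa)-\ppt(\fa)\le C_d/p$ for all
ideals in all complete regular local rings of dimension $d$ and residual
characteristic $p$?}

\subsection{The Cohen--Macaulay and Gorenstein hypotheses}

The Cohen--Macaulay hypothesis is used in Lemma~\ref{lem:poly}, where it
prevents the multiplicity from jumping in the limit. The Gorenstein
hypothesis allows us to test splitting on $H^d_\fm(R)$. \emph{In mixed
characteristic, is every complete klt local ring a splinter once $p$ is
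large in terms of its dimension and a lower bound for its normalized
volume?}

\end{document}
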